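\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{question}[theorem]{Question}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}
\numberwithin{equation}{section}
\renewcommand{\theenumi}{\roman{enumi}}

\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\C}{\mathbb C}
\newcommand{\F}{\mathbb F}
\newcommand{\Gm}{\mathbb G_m}
\newcommand{\sO}{\mathcal O}
\newcommand{\sX}{\mathcal X}
\newcommand{\sC}{\mathcal C}
\newcommand{\sM}{\mathcal M}
\newcommand{\sP}{\mathcal P}
\newcommand{\sL}{\mathcal L}
\newcommand{\bj}{\mathbf j}
\newcommand{\bm}{\mathbf m}
\DeclareMathOperator{\Res}{Res}
\DeclareMathOperator{\dlog}{dlog}
\DeclareMathOperator{\ord}{ord}
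\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\Fr}{Fr}
\DeclareMathOperator{\pr}{pr}

\title[Elliptic surfaces in Kummer towers]{Elliptic surfaces in Kummer towers:
uniform bounds for Mordell-Weil groups in one-parameter families}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
A non-isotrivial elliptic curve over $\C(t)$ acquires all its points in the
tower $\C(t^{1/n})$ at a finite level, by a recent theorem of Dolce and
Tropeano. We prove that in any algebraic one-parameter family of such curves a
single level works for every complex value of the parameter. In particular, the
Mordell-Weil rank is bounded independently of both $n$ and the parameter.
Equivalently, the Noether-Lefschetz locus of the primitive part of the $n$-th
layer is empty for all large $n$. Our methods are $p$-adic. They use the Manin
map, Frobenius structures on twisted de Rham cohomology, and an auxiliary
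function which excludes highly ramified parameters.
\end{abstract}

\maketitle

\section{Introduction}

Base change along $t\mapsto t^n$ is a basic source of elliptic surfaces of large
rank. Applied to the Inose surface of two elliptic curves $E_1$ and $E_2$, it
gives Kuwata's surfaces $F^{(n)}_{E_1,E_2}$ \cite{Kw}. For $n\le6$ these are K3
surfaces, whose Mordell-Weil lattices were described by Kumar and Kuwata
\cite{KK}. Their rank grows in two ways: as $n$ increases, and as the pair
$(E_1,E_2)$ specializes. It is natural to ask how far the two mechanisms can be
pushed together.

Put $K_n=\C(t^{1/n})$ and $K_\infty=\bigcup K_n$. An elliptic curve $E$ over
$\C(t)$ is \emph{non-isotrivial} if $j(E)\notin\C$.

\begin{question}\label{q}
Let $E$ range over the non-isotrivial members of an algebraic family. Is there a
single $N$ such that $E(K_\infty)=E(K_N)$ for all of them?
\end{question}

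For each $n$, the parameters at which new points appear over $K_n$ form a
Noether-Lefschetz locus. Such a locus is a countable union of subvarieties, and
for small $n$ it can be dense. For large $n$ it is cut out by many more
conditions than there are parameters, so on a curve the Zilber-Pink philosophy
suggests that it is finite. Question~\ref{q} asks for it to be empty. The
purpose of this article is to prove this for every one-parameter family, with no
hypothesis on the singular fibers, the monodromy or the field of definition
(Theorem~\ref{main}). We do not settle the question for families of higher
dimension, and our $N$ is not effective.

We recall some earlier work. Ranks in the tower $K_n$ were bounded for Delsarte
surfaces by Shioda \cite{Sh}, and for other special curves and families by
Stiller \cite{St}, Fastenberg \cite{Fa}, Berger \cite{Be} and, in prime power
degrees, Ulmer and Zarhin \cite{UZ}. The problem for an arbitrary fixed curve
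was raised by Silverman \cite{Si} and Ellenberg \cite{El}. Dolce and Tropeano
\cite{DT} have just solved it, for all abelian varieties and all abelian towers
with fixed branch locus. They reduce a section modulo a suitable prime, move its
character components around by Frobenius, and choose the successive steps so
that the space of candidates loses dimension. That mechanism is also the core of
Sections~\ref{sec:greedy} and~\ref{sec:det} below.

In a family, however, the prime cannot be adapted to the curve. An algebraic
parameter may be extremely close to a degenerate one, or extremely ramified, at
every small prime. We deal with the first problem by working with exact
$\ell$-adic determinants over a Noetherian ring. For the second, we observe that
a new point imposes many independent conditions, one for each of many
characters. As in the method of Siegel and Shidlovsky, we combine $M$ of them
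into a function that vanishes at the parameter to an order much larger than $M$.
If the parameter is near the edge of its residue disc, the zeros at its
conjugates force this function to grow faster than Frobenius allows. The bound
on growth is a variant of Dwork's estimate \cite{Dw}. The closest precedent we
know for the conclusion is Coleman's theorem on ramified torsion points
\cite{Co1}, extended in \cite{DP}, which concerns abelian integrals.

\subsection{Outline}
Section~\ref{sec:main} states the main theorem and reduces it to two statements,
according to whether a fixed prime divides $n$. Section~\ref{sec:wild} proves
the first. For the second, Section~\ref{sec:H} studies the twisted de Rham
cohomology of the family, and Section~\ref{sec:crys} attaches crystalline
classes to a new point. Sections~\ref{sec:inner} and~\ref{sec:edge} treat
parameters away from, and near, the edge of a residue disc.
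Section~\ref{sec:ex} gives examples.

\section{Elliptic surfaces in a Kummer tower}\label{sec:main}

\begin{definition}
An integer $n$ is a \emph{new level} for $E$ if a faithful character of
$\mu_n=\operatorname{Gal}(K_n/K_1)$ occurs in $E(K_n)\otimes\C$. A \emph{new
point} is then a non-torsion point of $E(K_n)$ all of whose components are
faithful.
\end{definition}

The faithful characters are conjugate over $\Q$. So new points exist at a new
level, and each faithful component of a new point is nonzero.

Let $B$ be an irreducible affine curve over $\C$, let $a_4,a_6\in\sO(B)[t]$, and
for $b\in B(\C)$ put
\[
E_b:\ y^2=x^3+a_4(b,t)\,x+a_6(b,t).
\]

\begin{theorem}\label{main}
There is an integer $N$ such that $E_b(K_\infty)=E_b(K_N)$ for every
$b\in B(\C)$ for which $E_b$ is a non-isotrivial elliptic curve. In particular,
the rank of $E_b(K_n)$ is bounded independently of such $b$ and of $n$.
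\end{theorem}

We deduce this from the following two results.

\begin{proposition}\label{wild}
Fix $h$, and let $p$ be a prime which is large in terms of $h$. Let $E$ be a
non-isotrivial curve $y^2=x^3+a_4x+a_6$, with $a_4,a_6\in\C[t]$ of degree at
most $h$. If $n$ is a new level for $E$ and $p\mid n$, then the prime-to-$p$
part of $n$ is bounded in terms of $h$ and $p$.
\end{proposition}

\begin{theorem}\label{tame}
Suppose that the generic member of the family is non-isotrivial. There are a
dense open $B'\subset B$ and infinitely many primes $\ell$ with the following
property: only finitely many $n$ prime to $\ell$ are new levels for some $E_b$
with $b\in B'(\C)$.
\end{theorem}

\begin{proof}[Proof of Theorem~\ref{main}]
We may assume that the generic member is non-isotrivial. Choose two large primes
$\ell_1,\ell_2$ as in Theorem~\ref{tame}. If $n$ is a new level for $E_b$ with
$b\in B'(\C)$, the two results bound the prime-to-$\ell_i$ part of $n$ for
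$i=1,2$. Hence they bound $n$. For each of the finitely many remaining $b$,
apply the same argument to the constant family with fiber $E_b$. Thus all new
levels divide some $N_1$.

It follows that the conjugates over $K_{N_1}$ of a point of $E_b(K_\infty)$
differ by torsion points. The torsion subgroup has order at most an absolute
constant $c$, because $X_1(m)$ has positive genus for $m>12$. So we may take
$N=c!\,N_1$. The rank of $E_b(K_N)$ is bounded in terms of the degree of its
conductor.
\end{proof}

\section{Levels divisible by $p$}\label{sec:wild}

We prove Proposition~\ref{wild}. Fix an isomorphism $\C\simeq\overline\Q_p$, and
assume that the equation of $E$ is minimal at all finite places. Let $P$ be a
new point of level $n=p^\nu n'$, with $\nu\ge1$ and $p\nmid n'$.

\subsection{The Manin map}
Let $S\subset\Gm$ be the set of zeros of $a_4a_6(4a_4^3+27a_6^2)$ and of
$dj/dt$. Its size is bounded in terms of $h$. The periods of $dx/y$ have the
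form $(a_4/a_6)^{1/2}f(j)$, where $f$ satisfies a fixed Fuchsian equation over
$\Q$ with singular points $0,1728,\infty$. By the chain rule, the Picard-Fuchs
operator is
\[
L=\theta^2+\alpha_1\theta+\alpha_0,\qquad \theta=t\,d/dt,
\]
where $\alpha_i$ is a polynomial of degree at most $2-i$, with coefficients in
$\Z_p$, in the functions $t/(t-\alpha)$ for $\alpha\in S$. Put $L_s=t^{-s}Lt^s$.

For $Q\in E(K_n)$ let $\mu(Q)=L\int_O^Q dx/y\in K_n$. Let $U_n$ be the preimage
of $\Gm\setminus S$ in the $t^{1/n}$-line, and let $V$ be the relative $H^1$ of
$E$. Then $H^1_{dR}(U_n,V)=\sO(U_n)/L\sO(U_n)$, and $\mu(Q)$ represents the class
of the divisor $Q-O$ (see \cite{Co2}). This class map is injective on
$E(K_n)\otimes\C$, by the theorem of Shioda and Tate.

Near a point above $\alpha\in S$, a multiple of $Q$ has a holomorphic elliptic
logarithm, and by minimality the periods are $o(|t-\alpha|^{-1})$. So $\mu(Q)$
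has at most a double pole there. Moreover, if $y$ is meromorphic at this point
and $Ly$ is a linear combination of functions $\mu(Q)$, then $y$ is holomorphic.

For an integer $a$ prime to $n$, put $s=a/n$, and let $t^s\mu_a$ be the
component of $\mu(P)$ in $t^s\C(t)$. It is nonzero. Set
\[
e_0=-\min\bigl(\tfrac14\ord_0a_4,\tfrac16\ord_0a_6\bigr),\qquad
e_\infty=-\max\bigl(\tfrac14\deg a_4,\tfrac16\deg a_6\bigr).
\]
As $E$ is non-isotrivial, the interval $I=(e_\infty,e_0)$ has length at least
$1/12$. The exponents of $L$ at $0$ lie in $\frac1{12}\Z$, so $L_sf=\mu_a$ has a
unique solution in $\C((t))$. After a ramified base change, $t^{-e_0}dx/y$ is a
N\'eron differential at $0$. Hence a multiple of $P$ has a logarithm which is a
Puiseux series with exponents $\ge e_0$. The same applies at $\infty$. Taking
components, we see that
\begin{equation}\label{vanish}
\text{for $s\in I$, the formal solutions of $L_sf=\mu_a$ at $0$ and $\infty$
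vanish there.}
\end{equation}

\subsection{Local functionals}
Let $D$ range over the discs $|t-t_D|<|t_D|$ that meet $S$, and use the
coordinate $w=t/t_D-1$ on $D$. Put
$\Pi_D=\prod_{\alpha\in S\cap D}(w-w(\alpha))^2$ and $d_D=\deg\Pi_D$. Choose
$\varrho\in p^\Q$ with $|p|<\varrho<1$ and $|w(\alpha)|<\varrho$ for all
$\alpha\in S$. Let $X$ be the complement in $\mathbb P^1$ of the discs
$|w|<\varrho$.

For the Gauss norm on a circle $|w|=\varrho$, the operators $\theta$ and
$\alpha_1$ have norm at most $\varrho^{-1}$, and $\alpha_0$ has norm at most
$\varrho^{-2}$. Therefore
\begin{equation}\label{small}
\|s^{-2}L_s-1\|<1\qquad\text{whenever }|s|\ge p.
\end{equation}
So $L_s$ is invertible on the functions on each circle, and on the functions on
$X$ with poles of bounded order at $0$ and $\infty$. Let $f_a=L_s^{-1}\mu_a$.
For $s\in I$, \eqref{vanish} and the residue theorem give
\begin{equation}\label{res}
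\sum_D\Res_D(f_a\,dt/t)=0,
\end{equation}
where $\Res_D$ is the residue along $|w|=\varrho$. Also, $f_a$ cannot extend
holomorphically into every $D$, since it would then be zero.

Put $u_1=t^{1/p^\nu}$, $u_2=t^{1/n'}$ and $s_0=1/p^\nu$. On $D$, choose a branch
$u_2=\tau_D(1+w)^{1/n'}$. For $Q\in E(K_n)$, expand $\mu(Q)$ on this branch in
the basis $1,u_1,u_1^2,\dots$ over the meromorphic functions on $D$, and let
$m_Q$ be the coefficient of $u_1$. Define a linear form on $\sO(D)$ by
\[
\lambda_Q(f)=\Res_D\bigl(f\cdot L_{s_0}^{-1}m_Q\ dt/t\bigr).
\]
Let $F=\Q_p(\mu_{p^\nu})$. Let $\sL_D$ be the $F$-span of the $\lambda_Q$, with
the norm $\|\lambda\|=\max_{i\ge0}|\lambda(w^i)|$.

\begin{lemma}\label{local}
\begin{enumerate}
\item $\dim_F\sL_D\le d_D$.
\item If $0\ne\lambda\in\sL_D$, then $|\lambda(w^i)|<\|\lambda\|$ for
$i\ge d_D$.
\end{enumerate}
\end{lemma}

\begin{proof}
(i) Let $Z$ be the part of a smooth projective model of $E/K_n$ lying over the
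chosen branch of $|w|\le\varrho$. View it as a smooth quasi-compact dagger
variety over $\C_p$. By \cite[Theorem~1.1]{CN}, the de Rham cohomology of such a
variety has a functorial $\Q_p^{\mathrm{nr}}$-structure with a semilinear
Frobenius. On the projective model, Frobenius multiplies divisor classes by $p$,
by the comparison theorem \cite{Ts1}. So the same holds on $Z$. Eigenvectors for
the eigenvalue $p$ which are independent over $\Q_p$ are independent over
$\Q_p^{\mathrm{nr}}$. Hence all linear relations among these classes in
$H^2_{dR}(Z)$ are defined over $\Q_p$.

By the residue sequence, allowing poles along the fibers over $S$ kills exactly
the span of their components. Let $R_D$ be the ring of overconvergent functions
on $|w|\le\varrho$, and pass to the $\mu_{p^\nu}$-eigenspace of $u_1$. We find
that the linear relations among the classes of the $m_Q$ in
$R_D[1/\Pi_D]/L_{s_0}R_D[1/\Pi_D]$ are defined over $F$.

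These classes come from $\Pi_D^{-1}R_D/L_{s_0}R_D$. This space has dimension at
most $d_D$, by Weierstrass division by $\Pi_D$ and by \eqref{small}, which also
holds for larger radii. Finally, if a combination of the $m_Q$ equals $L_{s_0}y$
with $y\in R_D[1/\Pi_D]$, then $y$ is holomorphic. The corresponding combination
of the $\lambda_Q$ is then zero.

(ii) Let $L^*_{s_0}$ be the adjoint for the pairing $\Res_D(fg\,dt/t)$. As
$\Pi_Dm_Q$ is holomorphic, $\lambda$ kills $s_0^{-2}L_{s_0}^*(\Pi_Dw^i)$. This
power series has integral coefficients and is congruent to $\Pi_Dw^i$ modulo
$p$. Since $\Pi_D$ reduces to $w^{d_D}$, the claim follows.
\end{proof}

\subsection{Proof of Proposition~\ref{wild}}\label{sec:greedy}
We use only exponents $s=s_0+a'/n'$, with $a'$ prime to $n'$. Let $\mu_{n'}$ act
on $u_2$. Uniqueness of the solution on a circle gives
\[
\Res_D(f\,f_a\,dt/t)=\tau_D^{-a'}\lambda_{D,a'}\bigl((1+w)^{-a'/n'}f\bigr),
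\qquad
\lambda_{D,a'}=\frac1{n'}\sum_{\zeta\in\mu_{n'}}\zeta^{-a'}\lambda_{\zeta^*P}.
\]
Choose an orthogonal basis of each $\sL_D$. Call all these vectors
$\lambda_\iota$, and write $t_\iota,\tau_\iota$ for the corresponding
$t_D,\tau_D$. There are at most $d=2\,\#S$ indices $\iota$. The coordinates
$C_\iota(a')$ of the $\lambda_{D,a'}$ lie in the unramified extension
$F(\mu_{n'})$ of $F$. The residue field of $F$ is $\F_p$, so
$C_\iota(pa')=\sigma C_\iota(a')$, where $\sigma$ is the Frobenius over $F$.

Suppose that $a'_k=p^ka'-j_kn'$ satisfies $s_k:=s_0+a'_k/n'\in I$, where
$k\ge1$. Then the $C_\iota=C_\iota(a')$ are not all zero, and \eqref{res} reads
\begin{equation}\label{rel}
\sum_\iota\sigma^k(C_\iota)\,\tau_\iota^{-p^ka'}\,t_\iota^{\,j_k}\,
\lambda_\iota\bigl((1+w)^{j_k-p^ka'/n'}\bigr)=0.
\end{equation}
The term of index $\iota$ has size at most
$|C_\iota|\,\|\lambda_\iota\|\,|t_\iota|^{s_0-s_k}$. Cut $I$ into $d^2$ equal
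open intervals. On one of them, say $I'$, no two of these functions of $s_k$
cross. So the set $\Xi$ of indices giving the largest one is constant on $I'$.
For $\iota\in\Xi$ the $|t_\iota|$ agree, and the $\|\lambda_\iota\|$ agree
modulo $|F^\times|$.

For any set $\Xi$ with these two properties, rescale the $\lambda_\iota$ by
elements of $F^\times$ and then by a common scalar, so that they have norm $1$.
Let $\Lambda_\iota(j)$ be the reduction of $\lambda_\iota((1+w)^j)$. By
Lemma~\ref{local}(ii) it is a polynomial in $j$ of degree less than $d_D<p$. By
orthogonality, the $\Lambda_\iota$ belonging to one disc are independent over
$\F_p$. Fix $\iota_0\in\Xi$ and let $\bar t_\iota$ be the reduction of
$t_\iota/t_{\iota_0}$; distinct discs give distinct values. These data do not
depend on $a'$. The leading term of \eqref{rel} gives a nonzero
$\gamma\in\overline\F_p^{\,\Xi}$ such that
\begin{equation}\label{lead}
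\sum_{\iota\in\Xi}\gamma_\iota^{p^k}\,\bar t_\iota^{\,j_k}\Lambda_\iota(j_k)=0
\qquad\text{whenever }s_k\in I'.
\end{equation}

We now choose $a'$ so that this is impossible. Given $\Xi$, let $\mathcal N$ be
the space of $\gamma$ such that
$\sum\gamma_\iota\bar t_\iota^{\,j}\Lambda_\iota(j)=0$ for all $j$. It contains
no nonzero $\F_p$-vector. The sum satisfies a linear recurrence in $j$ of order
at most $d$, so membership can be tested on any $d$ consecutive integers. If
$\gamma\ne0$, then $d+1$ consecutive Frobenius twists of $\gamma$ cannot all lie
in $\mathcal N$, since their span is defined over $\F_p$.

Choose $j_1,j_2,\dots$ in turn, prescribing at each step one of the small
intervals for $s_k$, so that the resulting intervals for $a'/n'$ are nested. As
$p$ is large, at least $d$ consecutive values of $j_k$ are available at each
step, whichever interval we prescribe. For a fixed pair $(I',\Xi)$, the
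solutions of the equations \eqref{lead} imposed so far form a vector space. If
it is nonzero, the previous paragraph lets us lower its dimension within $d+1$
steps. Treat all pairs $(I',\Xi)$ in succession. After a number of steps bounded
in terms of $d$, all these spaces are zero.

The final interval for $a'/n'$ has length bounded below in terms of $h$ and $p$.
If $n'$ is large, it contains a fraction with $a'$ prime to $n'$. This
contradicts \eqref{lead}. \qed

\section{The twisted cohomology of the family}\label{sec:H}

The rest of the proof concerns Theorem~\ref{tame}. Let $k\subset\C$ be a
countable algebraically closed field of definition for the family. We may
replace $B$ by a smooth projective model of any finite cover.

\subsection{The bundles $H(s)$}
Let $\Sigma\subset B$ be a large finite set and $B^\circ=B\setminus\Sigma$. Let
$U\subset\Gm\times B^\circ$ be the complement of a divisor, finite \'etale over
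$B^\circ$, such that the family gives an elliptic scheme $\sX^\circ\to U$. By
semistable reduction \cite{KKMS}, we may assume that $\sX^\circ$ is the
complement of a strict normal crossings divisor $D$ in a smooth projective
threefold $\sX$. We may also assume that $f:\sX\to B$ has reduced fibers, and
that $D$ has relative normal crossings over $B^\circ$.

For a divisor $\Delta$ supported on $D$ and an indeterminate $s$, put
\[
\sC(s,\Delta)=\bigl(\Omega^\bullet_{\sX/B}(\log D)(\Delta),\ d+s\dlog t\bigr).
\]
Over $B^\circ$, the complexes $\sC(s,0)$ and $\sC(s,-D)$ compute the cohomology
and the compactly supported cohomology of the fibers of $\sX^\circ$, twisted by
$t^s$. Changing $\Delta$ along components of $\dv t$ has no effect on this
cohomology \cite{EV}.

Let $H=H(s)$ be the saturation of the image of $R^2f_*\sC(s,-D)$ in
$R^2f_*\sC(s,0)$ modulo torsion. It is a vector bundle on $B_{k(s)}$ with a
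logarithmic connection $\nabla$. Let $r$ be its rank, and $\rho$ the rank of
$R^2f_*\sC(s,0)$. Over $B^\circ$, cup product makes $H(-s)$ dual to $H(s)$, and
multiplication by $t$ gives a horizontal isomorphism
$\mathsf T:H(s)\to H(s-1)$.

Let $m_0$ be the largest absolute value of a multiplicity in $\dv t$.

\begin{lemma}\label{basic}
\begin{enumerate}
\item At a point of $\Sigma$, the eigenvalues of the residue of $\nabla$ have
the form $ms$, with $m\in\Z$ and $|m|\le m_0$.
\item For $b\in B^\circ(k)$, the fiber $H_b$ has no proper nonzero
$k(s)$-subspace stable under $\mathsf T$. Its endomorphisms commuting with
$\mathsf T$ are the scalars in $k$.
\end{enumerate}
\end{lemma}

\begin{proof}
(i) Formally, $f=z_1\cdots z_e$, and up to a gauge transformation $t$ is a
monomial $\prod z_i^{m_i}$. The complex splits according to monomials
$z^\alpha$. On $f=0$ a monomial contributes only if $\alpha_i+m_is$ is the same
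for all $i\le e$, and some $\alpha_i$ with $i\le e$ is zero. The residue acts on
its contribution by this common value.

(ii) The fiber is the image of $H^1_c(U_b,V\otimes t^s)$ in
$H^1(U_b,V\otimes t^s)$. This is $\mathcal V\otimes_{k[\theta]}k(\theta)$ with
$s=-\theta$, where $\mathcal V$ is the module of global sections of the
intermediate extension of $V$ to $\Gm$. As $E_b$ is non-isotrivial, $V$ is
irreducible. So $\mathcal V$ is a simple $k[t^{\pm1},\theta]$-module, and its
Ore localization has no proper nonzero submodule. The endomorphisms then form a
finite-dimensional division algebra over $k$.
\end{proof}

\subsection{The Hodge condition}
The geometric genus of the $n$-th layer of $E_b$ is
$\sum_{0\le a<n}h^2(\sX_b,\sO(\lfloor\frac an\dv t\rfloor))$, and it tends to
infinity. So there is an open interval $I\subset(0,1)$ on which
$\Delta=\lfloor\tau\dv t\rfloor$ is constant and $Q=R^2f_*\sO(\Delta)$ has
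positive rank. The projection $\sC(s,\Delta)\to\sO(\Delta)$ induces a map
$H\to Q$ over $B^\circ$.

For real $\tau\in I$ the local system $t^\tau$ is unitary. By \cite{Zu,Ti},
$H(\tau)$ is the weight two part of the twisted cohomology. It is a polarizable
complex variation of Hodge structure, with $H(\tau)/F^1=Q$. We may take $\tau$
transcendental over $k$, so $H\to Q$ is generically surjective.

Let $q:H\to\sO$ be the composite with a nonzero rational linear form on $Q$. Put
$q_j(s)=q(s-j)\circ\mathsf T^j$. By Lemma~\ref{basic}(ii), the forms
$q_0,\dots,q_{r-1}$ are generically independent. After enlarging $\Sigma$, the
$q_j$ are regular on $B^\circ$, and
\begin{equation}\label{sep}
\begin{gathered}
\text{at each geometric point of $B^\circ$, for all but finitely many $s$,}\\
\text{the forms $q_j(s),\dots,q_{j+r-1}(s)$ are a basis of the dual of $H(s)$.}
\end{gathered}
\end{equation}
The exceptional set depends on the point and on $j$.

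Let $\Bbbk$ be the algebraic closure of $k(s)$. By \cite[1.11--1.13]{De}, the
variation $H(\tau)^\vee$ is a direct sum of tensor products of constant Hodge
structures with irreducible variations. Its top Hodge piece $Q^\vee$ is
therefore a sum of products of top pieces. Hence $H$ is semisimple, and over
$\Bbbk(B)$ the space $Q^\vee$ has a basis $(e_\alpha)$ such that each $e_\alpha$
lies in an irreducible direct summand $N_\alpha$ of the connection $H^\vee$.

\subsection{Independence of the twists}
Let $\Gamma$ be the differential Galois group of $H$ over $\Bbbk(B)$. It is
reductive. Its component group corresponds to an \'etale cover of $B^\circ$,
which is defined over $k$. Passing to this cover before choosing $\sX$, we
assume that $\Gamma$ is connected.

\begin{lemma}\label{indep}
If $s_1,\dots,s_M$ are algebraically independent over $k$, then every connection
$N_{\alpha_1}(s_1)\otimes\dots\otimes N_{\alpha_M}(s_M)$ is irreducible.
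\end{lemma}

\begin{proof}
It suffices to show that the Galois group of $\bigoplus H(s_i)$ contains the
product of the derived groups. The simple ideals of
$\operatorname{Lie}\Gamma$ define pairwise non-isomorphic subconnections of
$\operatorname{End}H$. If the claim fails, the Goursat-Ribet lemma gives two of
these, $\mathfrak g$ and $\mathfrak g'$, and an isomorphism
$\mathfrak g(s_1)\simeq\mathfrak g'(s_2)$ of Lie algebras with connection.
Specializing the second variable to $k$, we get an isomorphism
$\psi:\mathfrak g_0\otimes_k\Bbbk\to\mathfrak g$ with $\mathfrak g_0$ defined
over $k(B)$.

Now $\mathfrak g$ is the only simple ideal isomorphic to
$\mathfrak g_0\otimes\Bbbk$. Also $\psi$ is unique, since an automorphism of a
simple Lie algebra commuting with the adjoint group is trivial. So $\psi$ is
invariant under $\operatorname{Gal}(\Bbbk/k(s))$ and under $\mathsf T$. At a
general $b\in B^\circ(k)$, it embeds a simple Lie algebra in the endomorphisms
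of $H_b$ commuting with $\mathsf T$. This contradicts Lemma~\ref{basic}(ii).
\end{proof}

Define $\varepsilon$ and $A$, and then choose integers $M$ and $T$, by
\begin{equation}\label{const}
4r\varepsilon=|I|\Bigl(\frac{|I|}{2r}\Bigr)^r,\qquad A=\frac{4\rho}\varepsilon,
\qquad T>2MA+2,\qquad T\Bigl(1-\frac1r\Bigr)^M<1 .
\end{equation}
Fix a nonzero rational vector field $\partial$ on $B$. Let $N$ be a tensor
product as in Lemma~\ref{indep}. Let $N^0\subset N$ be spanned, over the
function field, by the pure tensors whose $i$-th factor is $e_{\alpha_i}$ for
some $i$.

\begin{lemma}\label{aux}
There is $\eta\in N$ such that $\nabla_\partial^{\,\nu}\eta\in N^0$ for
$0\le\nu<T$, and such that the $\nabla_\partial^{\,\nu}\eta$ with
$0\le\nu<\operatorname{rank}N$ are a basis of $N$.
\end{lemma}

\begin{proof}
The codimension of $N^0$ is $\prod(\operatorname{rank}N_{\alpha_i}-1)$, which is
at most $(1-1/r)^M\operatorname{rank}N$. Put $N^{-1}=N$ and
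$N^{\nu+1}=\{\eta\in N^\nu:\nabla_\partial\eta\in N^\nu\}$ for $\nu\ge0$. Then
$\nabla_\partial$ induces a linear injection
$N^\nu/N^{\nu+1}\to N^{\nu-1}/N^\nu$. By \eqref{const}, $N^{T-1}\ne0$. Any
nonzero element is a cyclic vector, since $N$ is irreducible.
\end{proof}

\subsection{The choice of $\ell$}\label{sec:ell}
Spread out the geometry over a finitely generated ring $R\subset k$, so that
$\sX\to B$ stays semistable and $\Sigma$ is a disjoint union of sections. There
is a polynomial $g\in R[s_1,\dots,s_M]$, with a unit coefficient, such that the
following holds over a finite \'etale cover of $R[s_1,\dots,s_M,1/g]$.
\begin{itemize}
\item The cohomology sheaves of $\sC(s_i,-D)$, $\sC(s_i,0)$ and
$\sC(s_i,\Delta)$ commute with base change, and the last two agree over
$B^\circ$. They are locally free modulo a subsheaf killed by a power of the
ideal of $\Sigma$, and $H(s_i)$ is a subbundle.
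\item The bases $(e_\alpha)$, horizontal projections onto the $N_\alpha$, and
for every $(\alpha_1,\dots,\alpha_M)$ the vector $\eta$, the inclusions and the
basis of Lemma~\ref{aux}, are all valid outside a relative effective divisor
$Z\supset\Sigma$ on $B$. So is the trivialization $\partial$.
\end{itemize}
From now on $C$ denotes constants depending only on these data. Fix
$0<v_0<1$, small in terms of these data. By \cite{Ca}, $R$ embeds in $\Z_\ell$
for infinitely many primes $\ell$. Fix such an $\ell$, large in terms of the
data and of $v_0$.

Suppose that $b\in B^\circ(\C)$, and that $E_b$ has a new point $P$ of level $n$
prime to $\ell$. We will reach a contradiction when $n$ is large in terms of all
the choices above. Embed a finitely generated field of definition of $b$ and $P$
in $\overline\Q_\ell$, over $R$.

\section{Crystalline classes}\label{sec:crys}

Let $W=W(\overline\F_\ell)$ and $K=W[1/\ell]$. Let $\sigma$ be the Frobenius,
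extended to $\overline K$, and normalize the valuation by $v(\ell)=1$.

Cover the formal completion of $B_{\Z_\ell}$ by finitely many affine charts.
Give each an \'etale coordinate $x$ and the Frobenius lift
$\Phi:x\mapsto x^\ell$. We use one chart for each point of $\Sigma$, in which
that point is $x=0$. For the other residue discs we use charts disjoint from
$\Sigma$. Let $\beta$ be the point of the residue disc of $b$ with
$\Phi\beta=\sigma\beta$, and put $z=x-x(\beta)$. We call the disc
\emph{singular} if $\beta\in\Sigma$. Define $y$ by $y^n=z$ on a singular disc and
by $y=z$ otherwise, and choose a point $y_0$ above $b$.

Let $Y$ be the normalization of $\sX\times_B\operatorname{Spec}W[[y]]$ in
$t^{1/n}$. Give it the log structure defined by $D$; in the singular case, give
the base the log structure defined by $y$. Then $Y$ is proper and log smooth
over $W[[y]]$ with reduced fibers, hence of Cartier type \cite{Ts2}.

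Let $\sM$ be the reflexive hull of its relative log de Rham $H^2$. It is a free
$W[[y]]$-module with a logarithmic connection, and with a horizontal Frobenius
$\Fr$ which is semilinear for $\sigma$ and $y\mapsto y^\ell$. By \cite{HK}, the
residue is nilpotent and $(\sM/y\sM)[1/\ell]$ is the log crystalline $H^2$ of
the closed fiber. On this space $\Fr$ is bijective, with slopes in $[0,2]$.

Let $\sM_a$ be the part of $\sM$ on which $\mu_n$ acts as it does on $t^{a/n}$.
For $a$ prime to $n$, the bundle $H(a/n)$ is a subconnection of
$\sM_a[1/\ell y]$. Let $S_a$ be the $K$-space of horizontal sections of $\sM_a$
on $|y|<1$. As the residue is nilpotent, $S_a$ injects into the fiber at $0$,
and allowing a pole at $0$ does not enlarge it.

\begin{lemma}\label{class}
For $a$ prime to $n$ there are nonzero $c_a\in S_a$, lying in $H(a/n)$, such
that $\Fr c_a=\ell c_{\ell a}$. If $a/n\in I$, the image of $c_a(y_0)$ in $Q$ is
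zero.
\end{lemma}

\begin{proof}
We follow the argument of Berthelot and Ogus \cite{BO}. Let $K'/K$ be a finite
extension over which $y_0$ and $P$ are defined, and let $Y'$ be the fiber of $Y$
over $y_0\in\sO_{K'}$. On a log regular scheme, a line bundle on the locus where
the log structure is trivial extends to a torsor under the group $\mathcal G$
generated by the log structure (see \cite{Ka}). So a multiple of $\sO(P-O)$
defines a $\mathcal G$-torsor $\sL$ on $Y'$. The multiple is needed to pass from
the log structure of a uniformizer to that of $y_0$.

Take $j$ so large that $\mathfrak m_{K'}^{\ell^j}\subset\ell\sO_{K'}$. On
$Y'\bmod\ell$ and on $Y\bmod(\ell,y^{\ell^j})$, the $\ell^j$-th power map of
$\mathcal G$ factors through the closed fiber. Hence $\sL^{\ell^j}\bmod\ell$ is
the pullback of a torsor on $Y\bmod(\ell,y^{\ell^j})$. The crystalline Chern
class of the latter is a horizontal section of $\sM[1/\ell]$ over the divided
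power envelope of $(\ell,y^{\ell^j})$, and $\Fr$ multiplies it by $\ell$.

After division by $\ell^j$, its value at $0$ does not depend on $j$. Letting
$j\to\infty$, we get a horizontal section $c$ on $|y|<1$ with $\Fr c=\ell c$.
Its value at $y_0$ is a nonzero multiple of the de Rham class of $P-O$. This
class lies in $F^1$ and has weight two, and its faithful components are nonzero.
Take for $c_a$ the components of $c$.
\end{proof}

For $v>0$, let $\|\cdot\|_v$ be the Gauss norm on $\sM$ along the circle
$v(z)=v$. Logarithms are to the base $\ell$.

\begin{lemma}\label{growth}
Fix $v>0$. For all but at most $\varepsilon\varphi(n)/2$ classes
$a\in(\Z/n)^\times$, every nonzero $c\in S_a$ satisfies
$\log\|c\|_{v/2}-\log\|c\|_v\le A$.
\end{lemma}

\begin{proof}
Choose a generator $\omega_a$ of $\det S_a$. Let $\nu_a(v)$ be the logarithm of
its norm, for the norm induced by $\|\cdot\|_v$ on the $K$-space $\det S_a$.
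Write $\Fr\omega_a=\delta_a\omega_{\ell a}$. Since $\Fr$ preserves $\sM$, we
have $\|\Fr c\|_{v/\ell}\le\|c\|_v$. Therefore
$\nu_{\ell a}(v/\ell)\le\nu_a(v)+v(\delta_a)$. Summing over $a$ and using the
bound on slopes, we get
\[
\sum_a\bigl(\nu_a(v/\ell)-\nu_a(v)\bigr)\le2\rho\,\varphi(n).
\]
We have $\|\cdot\|_v\le\|\cdot\|_{v/2}\le\|\cdot\|_{v/\ell}$, and the two outer
norms have a common orthogonal basis on $S_a$. So each term of the sum is
nonnegative, and bounds $\log\|c\|_{v/2}-\log\|c\|_v$ on $S_a$. The lemma
follows from the definition of $A$.
\end{proof}

\section{Parameters away from the edge of a residue disc}\label{sec:inner}

The goal of this section is the following statement. Its proof uses only that
the $c_a$ are nonzero horizontal sections of $H(a/n)$ with
$\Fr c_a=\ell c_{\ell a}$.

\begin{proposition}\label{inner}
Let $n$ be large. Let $y_1$ be a point of the disc lying over $B^\circ$, and
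consider the integers $a$ prime to $n$ with $a/n\in I$.
\begin{enumerate}
\item If $v(z(y_1))\ge v_0$, then $q(c_a(y_1))\ne0$ for some $a$.
\item If $z(y_1)=\ell$, this holds for at least $\varepsilon\varphi(n)$ values
of $a$.
\end{enumerate}
\end{proposition}

By Lemma~\ref{class}, part (i) already gives a contradiction when
$v(z(b))\ge v_0$.

\subsection{A set of exponents}
We view $a/n$ both as an $\ell$-adic number $s$ and as a real number $\tau$.
Choose a nonzero polynomial $g_1$ outside whose zeros the bundles
$H(\pm\ell^is)$, their duality, and the forms $q_j(\ell^is)$ specialize, for
$0\le i\le r$ and $0\le j\le\ell^i$. For small $\kappa>0$, the compact set
\[
\Omega=\{s\in\Z_\ell:\ |g_1(s)|\ge\kappa,\ \
|ds+\nu|\ge\kappa\nu^{-3}\text{ for integers }\nu\ge1,\ 0<|d|\le2m_0\}
\]
has Haar measure at least $1/2$.

\begin{lemma}\label{equi}
Every nonempty open and closed subset $\Omega'$ of $\Omega$ has positive
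measure. For an interval $J\subset(0,1)$, the number of $a$ prime to $n$ with
$a/n\in J$ and $a/n\in\Omega'$ is
$\bigl(|J|\operatorname{vol}\Omega'+o(1)\bigr)\varphi(n)$, uniformly in $J$.
\end{lemma}

\begin{proof}
Take a class modulo $\ell^e$ which meets $\Omega$ and on which $|g_1|$ is
constant. Each excluded ball meeting the class occupies at most $1/\ell$ of it.
For each $d$ the corresponding $\nu$ are congruent modulo $\ell^e$, so all but
the first ball have total measure at most $2\ell^{-3e}$. As $\ell$ is large, a
positive part of the class remains.

By inclusion and exclusion, the number of $a$ prime to $n$ with $a/n$ in $J$ and
in a given class modulo $\ell^e$ is $|J|\ell^{-e}\varphi(n)+O(2^{\omega(n)})$.
The condition for $(d,\nu)$ can fail at $a/n$ only if the nonzero integer
$da+\nu n$ exceeds $\nu^3/\kappa$ in absolute value. This forces
$\nu=O(\sqrt n)$. So the conditions with $\nu>\nu_0$ remove
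$O(\nu_0^{-2}\varphi(n)+2^{\omega(n)}\sqrt n)$ values. Let $n\to\infty$ and then
$\nu_0\to\infty$.
\end{proof}

\subsection{Continuity in the exponent}
After refining the charts to finitely many affinoids and partitioning $\Omega$,
we choose frames and regard maps of bundles as matrices. Below, $s'$ denotes
$\ell^is$ with $s\in\Omega$ and $i\le r$.

\emph{Frobenius.} For $s'\in\Z_\ell$, the connection $d+s'\dlog t$ on $\sO$ or
$\sO(-D)$ is a log crystal on $\sX$. Its Frobenius pullback maps to the crystal
with exponent $\ell s'$. Modulo $\ell^e$, the crystals and this map depend only
on $s'$ modulo $\ell^e$. So on each chart, for $i<r$, functoriality gives a
horizontal map
\[
\phi(s'):\Phi^*H(s')\longrightarrow H(\ell s'),
\]
which is continuous in $s$ for the supremum norm. It multiplies the cup product
by $\ell^2$, so it is invertible off $\Sigma$.

For $s'=a/n$ we have $\Fr=\phi(s')\circ\sigma$ on a singular disc, and at the
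center of any other disc. Indeed, for large $e$ the crystal $t^{a/n}\sO(-eD)$
maps both to $t^{a/n}\sO$ and to the direct image of $\sO_Y$, compatibly with
Frobenius, and its cohomology surjects onto $H(a/n)$ over $B^\circ$.

\emph{Parallel transport.} On a non-singular disc, let $\Psi(s';\beta,z)$ be
parallel transport in $H(s')$ from $\beta$ to the point with coordinate $z$. On
a singular disc, let $\mathsf R$ be the residue, and let $\pr_m$ be the
projection onto its generalized eigenspace for $ms'$. Let
$\Psi=\sum\Psi_\nu z^\nu$, with $\Psi_0=1$, be the gauge transformation from
$d+\mathsf R\,dz/z$ to $\nabla$. It exists because no two eigenvalues differ by
a nonzero integer.

We claim that $\Psi^{\pm1}$ converges on $v(z)\ge v_0$, uniformly in
$s\in\Omega$ and $\beta$. The integral de Rham complexes give $\nabla$-stable
lattices, which are commensurable with our frames uniformly on the compact set
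$\Omega$. In these lattices, the $\nu$-th Taylor coefficient on a non-singular
disc has norm at most $|\nu!|^{-1}$. On a singular disc, the recursion for
$\Psi_\nu$ inverts $\nu+\operatorname{ad}\mathsf R$. By Lemma~\ref{basic}(i) and
the definition of $\Omega$,
\[
\|\Psi_\nu\|\le\prod_{|d|\le2m_0}\ \prod_{1\le\nu'\le\nu}|\nu'+ds'|^{-r^2}
\ll\nu^C\ell^{C\nu/(\ell-1)}.
\]
The inverse is treated in the same way. The claim follows, since
$\ell-1>C/v_0$. Each coefficient is continuous in $s$, so $\Psi$ is continuous
for the supremum norm.

On a singular disc, the absence of integer differences also gives
\[
\phi(s';z)\,\Psi(s';z^\ell)=\Psi(\ell s';z)\,\phi(s';0).
\]
In particular $\phi(s';0)$ is invertible.

For $s'=a/n$ we can now write
\[
c_a=\Psi\sum_my^{-am}\pr_m\gamma_a\quad\text{(singular disc)},\qquad
c_a=\Psi\gamma_a\quad\text{(other discs)},
\]
with $0\ne\gamma_a\in H(s')_\beta$. In both cases
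$\ell\gamma_{\ell a}=\phi(s';\beta)\,\sigma\gamma_a$.

\subsection{The determinant}\label{sec:det}
Call $\bj=(j_1,\dots,j_r)\in\Z^r$ a \emph{string} if the intervals
$\ell^{-i}(j_i+I)$ are nested and contained in $(0,1)$. Let $I_\bj$ be the last
of them.

Suppose that $s=a/n\in\Omega$ and $\tau=a/n\in I_\bj$, and put
$a_i=\ell^ia-j_in$. Then $a_i/n\in I$. Applying $\sigma^{-i}$, we see that
$q(c_{a_i}(y_1))=0$ if and only if $\gamma_a$ is killed by the linear form
\begin{equation}\label{row}
q_{j_i}(\ell^is)\circ\Psi(\ell^is;\beta_i,z_i)\circ
\Bigl(\sum_m\xi_i^m\pr_m\Bigr)\circ
\phi(\ell^{i-1}s;\beta_i)\circ\dots\circ\phi(s;\beta_1).
\end{equation}
Here $\beta_i=\sigma^{-i}\beta$, $z_i=\sigma^{-i}z(y_1)$ and
$\xi_i=(\sigma^{-i}y_1)^{-\ell^ia}$. On a non-singular disc the middle factor is
omitted.

We now regard $\beta_r$ and $z_1,\dots,z_r$ as variables, with
$\beta_i=\Phi^{r-i}\beta_r$ and $v(z_i)\ge v_0$. In the singular case $\beta_r$
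is the fixed point of $\Sigma$. These variables range over a finite union $\sP$
of affinoids, which does not depend on $n$ or $b$. After clearing the poles of
the $q_j$ along $\Sigma$, the determinant of the $r$ forms \eqref{row} is
\[
\sum_{\bm}f_{\bj,\bm}(s)\,\xi_1^{m_1}\cdots\xi_r^{m_r},\qquad |m_i|\le m_0,
\]
where each $f_{\bj,\bm}:\Omega\to\sO(\sP)$ is continuous. In the non-singular
case only $\bm=0$ occurs. At the point $\mathfrak p\in\sP$ defined by $y_1$, the
term of index $\bm$ has absolute value
\begin{equation}\label{term}
|f_{\bj,\bm}(s)(\mathfrak p)|\cdot|z(y_1)|^{-\tau\sum m_i\ell^i}.
\end{equation}
The integers $\sum m_i\ell^i$ are distinct, because $\ell>2m_0$. If one of the
numbers \eqref{term} is nonzero and larger than all the others, the determinant
is nonzero. Then $q(c_{a_i}(y_1))\ne0$ for some $i$.

\begin{lemma}\label{digits}
Let $\mathfrak p$ be a Berkovich point of $\sP$, with all $z_i\ne0$ in the
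singular case. For all but finitely many $s\in\Omega$, the intervals $I_\bj$ for
which some $f_{\bj,\bm}(s)(\mathfrak p)$ is nonzero have total length at least
$4r\varepsilon$.
\end{lemma}

\begin{proof}
Set all $\xi_i=1$. Then \eqref{row} is $q_{j_i}(\ell^is)$ composed with an
isomorphism independent of $\bj$. Suppose that the first $i-1$ forms have been
chosen and are independent. At least $\ell|I|-2$ consecutive values of $j_i$ are
available. By \eqref{sep}, among any $r$ consecutive values there is one for
which the $i$-th form is independent of the previous ones. This leaves at least
$\ell|I|/2r$ choices at each step. The intervals $I_\bj$ are disjoint and have
length $\ell^{-r}|I|$, so we conclude by \eqref{const}.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{inner}]
(i) Let $f$ be one of the maps $f_{\bj,\bm}$. The ideal generated by $f(\Omega)$
in the Noetherian Banach algebra $\sO(\sP)$ is closed, and is generated by
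finitely many values of $f$. By the open mapping theorem, any sufficiently small
element of the ideal is a combination of these values with coefficients of norm
less than $1$. So $\Omega$ has a finite partition into open and closed sets such
that, for $s,s'$ in the same part and every $\mathfrak p$,
\[
|f(s)(\mathfrak p)-f(s')(\mathfrak p)|<\sup_\Omega|f(\cdot)(\mathfrak p)|
\]
unless the right side is zero. Thus for each $\mathfrak p$ there is a part on
which $|f(s)(\mathfrak p)|$ equals its supremum throughout.

Now take the point $\mathfrak p$ defined by $y_1$. By Lemma~\ref{digits} there
is a string $\bj$ for which the suprema are not all zero. Replace
$|f_{\bj,\bm}(s)(\mathfrak p)|$ by its supremum in \eqref{term}. Any two of the
resulting nonzero functions of $\tau$ cross at most once. So a single $\bm$
dominates on an interval $J\subset I_\bj$ of length at least
$(2m_0+1)^{-2r}|I_\bj|$. By Lemma~\ref{equi}, some $a/n$ lies in $J$ and in a
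part where this $f_{\bj,\bm}$ attains its supremum. For this $a$ the determinant
is nonzero. Only finitely many parts are involved, so the lower bound on $n$
does not depend on $\mathfrak p$.

(ii) Let $\mathcal K$ be the compact set of Berkovich points of $\sP$ with all
$|z_i|=|\ell|$. Consider the triples
$(\mathfrak p,s,\tau)\in\mathcal K\times\Omega\times(0,1)$ such that $\tau$ lies
in some $I_\bj$, and one of the numbers \eqref{term} is nonzero and larger than
all the others. They form an open set. By Lemma~\ref{digits}, its slice over
each $\mathfrak p$ has measure at least $2r\varepsilon$.

So each slice contains a finite union of boxes $\Omega'\times J$ of measure
greater than $r\varepsilon$, with $\Omega'$ open and closed and $J$ a compact
interval. The same union works for all nearby $\mathfrak p$. By compactness,
finitely many such unions suffice. Lemma~\ref{equi} then shows that for large
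$n$ the determinant is nonzero for at least $r\varepsilon\varphi(n)$ values of
$a$. Each of them gives some $a_i$ with $q(c_{a_i}(y_1))\ne0$, and a given
integer arises in this way from at most $r$ values of $a$.
\end{proof}

\section{Parameters near the edge of a residue disc}\label{sec:edge}

It remains to exclude the case where $v=v(z(b))$ satisfies $0<v<v_0$.

\subsection{The auxiliary function}
By Proposition~\ref{inner}(ii), there are at least $\varepsilon\varphi(n)$
values of $a$, with $a/n\in I$, for which $q(c_a)$ is not identically zero on
the disc. At least $\varepsilon\varphi(n)/2$ of them satisfy the bound of
Lemma~\ref{growth}. For large $n$ the corresponding fractions $a/n$ meet at
least $\varepsilon\ell/4$ classes modulo $\ell$, which is more than $\deg g$. We
can therefore choose $a_1,\dots,a_M$ among them such that $g(s_1,\dots,s_M)$ is
a unit, where $s_i=a_i/n$.

As $W$ is strictly henselian, all the objects of Section~\ref{sec:ell}
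specialize to $W$ at these exponents. On our disc, $Z$ is defined by a series
$f_Z\in W[[z]]$ of Weierstrass degree at most $C$. This has two consequences.
First, the zeros of $f_Z$ have valuation at least $1/C$, so $b\notin Z$ because
$v_0$ is small. Second, $\|f_Z\|_{v'}\ge\ell^{-Cv'}$ for every $v'>0$. Hence
each of our maps, and each change of basis, has norm at most $\ell^{Cv'}$ on the
circle $v(z)=v'$.

The same bound compares the norms on $H(s_i)$ and $\sM_{a_i}$. Indeed, the
$a_i$-component of the direct image of $\sO_Y$ lies between the pullback of
$t^{s_i}\sO(\Delta)$ and $z^{-1}$ times this pullback.

For each $i$ choose $\alpha_i$ such that
$F_i=\langle c_{a_i},e_{\alpha_i}\rangle$ is not identically zero. By
Lemma~\ref{class}, $F_i(y_0)=0$. Let $c'_i\in S_{a_i}$ be the projection of
$c_{a_i}$ to the summand dual to $N_{\alpha_i}$. It is nonzero, and
$\langle c_i',e_{\alpha_i}\rangle=F_i$. With $\eta$ as in Lemma~\ref{aux}, put
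\[
G=\langle c'_1\otimes\dots\otimes c'_M,\ \eta\rangle .
\]
The $c_i'$ are horizontal, so
$\partial^\nu G=\langle\bigotimes c'_i,\nabla_\partial^{\,\nu}\eta\rangle$. For
$\nu<T$ this is a combination of the $F_i$ with coefficients regular at $y_0$.
Hence $G$ vanishes at $y_0$ to order at least $T$.

\subsection{Proof of Theorem~\ref{tame}}
The $\partial^\nu G$ with $\nu<\operatorname{rank}N$ are the coordinates of
$\bigotimes c_i'$ in a basis. In particular $G\ne0$. The operator $z\,d/dz$ does
not increase Gauss norms, since $\ell\nmid n$. So the norm of $G$ controls the
norms of all these coordinates, and we obtain
\[
\Bigl|\log\|G\|_{v'}-\sum_i\log\|c_i'\|_{v'}\Bigr|\le Cv'\qquad(v'>0).
\]
Multiplying $G$ by a bounded power of $f_Z$, we get a series $G_1\in K[[y]]$
which converges on $|y|<1$. By Lemma~\ref{growth} and the choice of $v_0$,
\begin{equation}\label{upper}
\log\|G_1\|_{v/2}-\log\|G_1\|_v\le MA+Cv\le MA+1 .
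\end{equation}

Let $\mathsf E$ be the minimal polynomial of $y_0$ over $K$. All its roots have
valuation $v(y_0)$, so
\[
\log\|\mathsf E\|_{v/2}-\log\|\mathsf E\|_v
=\tfrac12v(y_0)\deg\mathsf E=\tfrac12v(\mathsf E(0))\ge\tfrac12 .
\]
The last inequality holds because $\mathsf E(0)$ lies in the maximal ideal of
$W$. Since $G_1$ has coefficients in $K$, the quotient $G_1/\mathsf E^T$ is
holomorphic on the disc. Its Gauss norm does not decrease with the radius. So
the left side of \eqref{upper} is at least $T/2$, which contradicts
\eqref{const}.

Thus for large $n$ prime to $\ell$, no $E_b$ with $b\in B^\circ(\C)$ has a new
point of level $n$. The curve $B^\circ$ was chosen before $\ell$, and we take
for $B'$ its image in the original base. \qed

\section{Examples}\label{sec:ex}

\begin{example}
For $E_1:y^2=x^3+ax+b$ and $E_2:y^2=x^3+cx+d$, the curves of \cite{Kw,KK} are
\[
F^{(n)}_{E_1,E_2}:\ Y^2=X^3-3ac\,X+
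\frac1{64}\Bigl(\Delta_{E_1}t^n+864\,bd+\frac{\Delta_{E_2}}{t^n}\Bigr).
\]
They are non-isotrivial when $j(E_1)j(E_2)\ne0$. Let the pair move along any
curve, for instance a modular curve $X_0(m)$. The rank of $F^{(1)}$ then jumps
at infinitely many points, namely at pairs with complex multiplication, and
these have unbounded degree over $\Q$. Nevertheless, by Theorem~\ref{main}, one
layer contains all the points of the tower for every non-isotrivial member.
\end{example}

\begin{example}
Shioda's method \cite{Sh} applies to equations with four monomials, which have
no moduli. The next case is that of five monomials, such as
\[
y^2=x^3+t^{\,i}x+t^{\,j}+\lambda t^{\,k},
\]
where one coefficient cannot in general be scaled away. For fixed $i,j,k$,
Theorem~\ref{main} bounds the rank of these curves over $\C(t^{1/n})$
independently of $n$ and of $\lambda\in\C$, as long as the curve is
non-isotrivial.
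\end{example}

\end{document}
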